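\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\dB}{\partial_-\mathcal B}
\newcommand{\Cb}{\underline C}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathsf F}
\newcommand{\Ub}{\bar U}
\allowdisplaybreaks

\begin{document}

\title{Shock Development without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christodoulou and Lisibach continued a spherically symmetric barotropic flow past its first singularity as a flow containing a shock. Without symmetry such a continuation has been known only for the restricted problem, in which the entropy and vorticity produced by the shock are discarded. We solve the unrestricted problem, locally in time, for the relativistic and the Newtonian Euler equations with a general equation of state in any dimension. No symmetry is assumed, and the flow ahead of the shock may carry vorticity and variable entropy. The solution is unique in a class of piecewise Lipschitz solutions. Behind the shock it is smooth except on two characteristic hypersurfaces, across which its gradient is continuous, with a square-root modulus of continuity.
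\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A compression wave in a perfect fluid steepens until its gradient is infinite, and from then on the flow contains a shock. In three space dimensions the first half of this statement was made precise by Christodoulou \cite{C07}, who determined the boundary of the maximal classical development. He formulated the second half as the \emph{shock development problem}. Its data are singular and its shock starts with zero strength, so Majda's theory of shock fronts \cite{Ma} does not apply.

For flows depending on one space variable the problem is well understood. The $p$-system was treated in \cite{Le,CD}, spherically symmetric gas flow in \cite{Y}, and strictly hyperbolic systems in \cite{DY,YZW}. Christodoulou and Lisibach \cite{CL} proved existence, uniqueness and regularity for a relativistic barotropic fluid in spherical symmetry. Buckmaster, Drivas, Shkoller and Vicol \cite{BDSV} treated azimuthal symmetry and found two weak singularities which emerge together with the shock.

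Without symmetry there is a result for scalar laws \cite{YZL} and, closest to this paper, the monograph of Christodoulou \cite{C19}. It solves the \emph{restricted} problem: the entropy jump is neglected, the flow remains irrotational, and not all of the jump conditions hold. The boundary of the maximal development in the presence of vorticity has been constructed in \cite{AS1,AS2,SV}. To our knowledge the unrestricted problem has remained open. We solve it here. This removes both the symmetry and the barotropic assumption from the existence theorem of \cite{CL}.

\subsection{Shock Development}
Near the first singularity, the boundary of the maximal development consists of a singular hypersurface $\mathcal B$ and an incoming characteristic hypersurface $\Cb$, with a common past boundary $\dB$ of codimension two. One looks for a hypersurface $\K$ issuing from $\dB$, and for a solution in the wedge between $\Cb$ and $\K$ which is joined to the prior solution continuously across $\Cb$ and by a shock across $\K$.

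Our only hypothesis is that $\dB$ is nondegenerate and that the prior solution is smooth in acoustical coordinates (Definition \ref{def:prior}). Theorem \ref{thm:ex} gives a solution satisfying all the jump conditions, with an entropy jump of exact order $t^{3/2}$. Theorem \ref{thm:un} gives uniqueness under bounds on first derivatives only. Theorem \ref{thm:reg} describes the regularity. All statements are local near $\dB$. We do not prove that the H\"older exponent in Theorem \ref{thm:reg} is sharp, nor an analogue of the smoothness in characteristic coordinates obtained in \cite{CL,C19}.

The prior solution extends to a three-valued function, and we seek the state behind the shock as a perturbation of one of its branches. In Section \ref{sec:formal} we solve the problem to infinite order at $\dB$. Derivatives along $\dB$ may be lost in this step, so integration along characteristics suffices. The remaining error is removed by a Nash--Moser iteration. Since this error vanishes to infinite order, large negative powers of $t$ can be used as weights, and they absorb all commutators of size $1/t$.

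The main point is the energy estimate for the linearized problem, Proposition \ref{prop:energy}. We extend the displacement of the shock into the wedge as a solution $\Phi$ of the acoustical wave equation and subtract the potential flow $d\Phi$ from the perturbation. The remainder, which carries the vorticity and the entropy, satisfies a dissipative boundary condition. The potential satisfies an oblique one. The coupling between the two is small.

Several ingredients are borrowed. Approximation to high order, the good unknown and Nash--Moser iteration were combined by Alinhac \cite{Al89} for rarefaction waves, and approximation to high order is also central to \cite{C19}. Comparison with a multivalued solution is familiar from one dimension \cite{Le,BDSV}. Multiplier estimates for shocks in potential flow appear in \cite{MT,C19}. Estimates uniform in the strength of a weak shock are due to M\'etivier \cite{Me} and Francheteau--M\'etivier \cite{FM}. We also use Alinhac's ghost weight \cite{Al01}.

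\section{Perfect Fluids}

\subsection{Equations of Motion}
Let $d\ge1$ be the dimension of space. The pressure $p$ is a smooth function of the enthalpy $h$ and the entropy $s$ per particle. We assume that density, temperature and sound speed are positive, the last being less than the speed of light in the relativistic case. Barotropic fluids are a special case.

Following \cite{C07,C19} we use the one-form $\beta$. For a relativistic fluid with velocity $u$ it is $\beta_\mu=-hu_\mu$. For a Newtonian fluid with velocity $v$ its components are $(h+|v|^2/2,-v)$. In both cases $h$ is a function of $\beta$. Our unknown is $U=(\beta,s)\in\mathbb R^{d+2}$. In arbitrary spacetime coordinates $z$ we multiply the pressure by the volume density and regard it as a function $p(z,U)$, as in the variational principle of \cite{Sc}. Set
\[
J^\mu=\frac{\p p}{\p\beta_\mu},\qquad G^{\mu\nu}=\frac{\p^2p}{\p\beta_\mu\p\beta_\nu}.
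\]
Then $J$ is the particle current, $G$ is a multiple of the inverse acoustical metric with signature $(+,-,\dots,-)$, and $p_s=\p p/\p s<0$. The conservation of particles, energy and momentum reads
\begin{equation}\label{eq:cons}
\p_\mu\big(F^\mu(z,U)\big)=\Big(0,\frac{\p p}{\p z^\nu}\Big),\qquad F^\mu=\big(J^\mu,\;p\,\delta^\mu_\nu-\beta_\nu J^\mu\big).
\end{equation}

We write $z=(t,x,y)$ with $y\in\mathbb R^{d-1}$. The indices $i,k$ refer to $y$, and the index $a$ to $(t,y)$. Suppose that $G^{tt}>0$ and $J^t>0$. With $\F^\mu=\p F^\mu/\p U$ and $A^\mu=(\F^t)^{-1}\F^\mu$, the system becomes
\begin{equation}\label{eq:ql}
A^\mu(z,U)\p_\mu U=S(z,U).
\end{equation}
It is well known to be symmetric hyperbolic: there is a smooth $\A^t>0$ such that all $\A^\mu=\A^tA^\mu$ are symmetric. The matrix $A^x-\eta_iA^i$ has eigenvalues $\lambda_0>\lambda_1>\lambda_2$, functions of $(z,U,\eta)$, of multiplicities $1,d,1$. The covector $dx-\eta_idy^i-\lambda_jdt$ is null for $G$ if $j=0,2$, and annihilates $J$ if $j=1$. Let the rows of $L_j$ be a smooth basis of left eigenvectors for $\lambda_j$. Let $L$ be the square matrix formed by $L_0,L_1,L_2$. We need two standard facts.
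\begin{itemize}
\item Since the multiplicities are constant, the $j$-th diagonal block of $LA^iL^{-1}$ is the scalar $c_j^i=-\p\lambda_j/\p\eta_i$.
\item The eigenvalue $\lambda_1$ is linearly degenerate: $\p_U\lambda_1\cdot Y$ depends only on $L_0Y$ and $L_2Y$.
\end{itemize}

Put $\mathbf b=(1,-\beta_\nu)$ and $\varrho=(dx,0)$. A variation $Y=(\dot\beta,\dot s)$ of $U$ induces variations $\dot p$, $\dot J$, and
\[
\F^\mu Y=\dot J^\mu\,\mathbf b+\big(0,\;\delta^\mu_\nu\dot p-J^\mu\dot\beta_\nu\big).
\]
Hence, for every function $\Phi$,
\begin{gather}
\F^x\varrho=G^{xx}\,\mathbf b,\qquad \F^\mu\p_\mu(d\Phi,0)=(G^{\mu\nu}\p_\mu\p_\nu\Phi)\,\mathbf b,\label{eq:id1}\\
\F^x(d\Phi,0)+\p_a\Phi\,\F^a\varrho=(B\Phi)\,\mathbf b,\qquad B:=G^{xx}\p_x+2G^{xa}\p_a.\label{eq:id2}
\end{gather}
Moreover, if $J^x\ne0$, then
\begin{equation}\label{eq:id3}
\F^x\ \text{induces an isomorphism}\ \ \mathbb R^{d+2}/\mathbb R\varrho\to\mathbb R^{d+2}/\mathbb R\mathbf b,
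\end{equation}
because the components of $\F^xY$ modulo $\mathbf b$ are $-J^x\dot\beta_a$ and $J^a\dot\beta_a+p_s\dot s$.

\subsection{Jump Conditions}
Let $\K$ be the graph $x=\varphi(t,y)$, with the state $U_+$ behind it ($x<\varphi$) and the state $U_-$ ahead. Write $[f]=f_+-f_-$. The jump conditions are
\begin{equation}\label{eq:RH}
[F^x]-\p_a\varphi\,[F^a]=0.
\end{equation}
Let $\hat\F^\mu$ be the mean of $\F^\mu$ on the segment from $U_-$ to $U_+$. For small jumps the matrix $(\hat\F^t)^{-1}(\hat\F^x-\p_i\varphi\,\hat\F^i)$ has a simple eigenvalue $\sigma$ close to $\lambda_0$, with an eigenvector $\hat R$. Both are smooth functions of $(z,U_+,U_-,\p_y\varphi)$, symmetric in $U_\pm$. The conditions \eqref{eq:RH} hold if
\begin{equation}\label{eq:Hug}
\p_t\varphi=\sigma,\qquad [U]\in\mathbb R\hat R.
\end{equation}

With $\xi=dx-d\varphi$ and $J\cdot\xi\neq0$, the conditions \eqref{eq:RH} say that $[J\cdot\xi]=0$, $[\beta]=\kappa\xi$ and $[p]=\kappa J\cdot\xi$ for some number $\kappa$. Let $\pi(\tau)=p(z,\beta_-+\tau\xi,s_-)$. The trapezoidal rule for $\int_0^\kappa\pi'$ then gives the classical formula
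\begin{equation}\label{eq:ds}
p_s\,[s]=\tfrac1{12}\pi'''(0)\kappa^3+O(\kappa^4).
\end{equation}

\section{Setting the Scene}

\subsection{Boundary of the Maximal Development}

\begin{definition}\label{def:prior}
A \emph{nondegenerate prior solution} near a point $o$ is given by coordinates $(t,x,y)$ centered at $o$ and by $C^\infty$ functions $x^*(t,w,y)$, $U^*(t,w,y)$ near the origin, with the following properties.
\begin{enumerate}
\item $x^*=\alpha_1(y)w^3-\alpha_2(y)tw+O(t^2+|t|w^2+w^4)$, with $\alpha_1,\alpha_2>0$.
\item On $\dB=\{t=w=0\}$ we have $G^{tt}>0$, $J^t>0$, $G^{xx}=0$, $J^x<0$ and $\p_wU^*\ne0$.
\item Under the map $(t,w,y)\mapsto(t,x^*,y)$, the function $U^*$ gives a solution of \eqref{eq:ql} on the image of
\[
\{w\ge0,\ \p_wx^*>0\}\cup\{w\le0,\ t<\underline t(w,y)\}.
\]
Here $\underline t=O(|w|^3)$ is smooth, and its graph is mapped to the incoming acoustically null hypersurface $\Cb$ issuing from $\dB$.
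\end{enumerate}
\end{definition}

This is the configuration of \cite[Chapter 15]{C07}, from which \cite{CL,C19} start, written in coordinates in which $\dB=\{t=x=0\}$ and $x=0$ is tangent to the outgoing null hyperplanes along $\dB$. The Jacobian $\p_wx^*$ is a positive multiple of the inverse foliation density $\mu$. Condition (1) says that on $\dB$ the function $\mu$ and its first derivative across the foliation vanish, its second derivative is positive, and its derivative along the sound rays is negative. The values of $x^*,U^*$ outside the region in (3) are an arbitrary smooth extension.

We normalize the coordinates, using coefficients which depend on $y$. First replace $t$ by the linear combination of $t$ and $x$ for which the three characteristic speeds $\lambda_j$ at $\eta=0$ become $0,-1,-2$ on $\dB$. The new $dt$ is timelike, being half the sum of the future null covectors $-dx$ and $dx+2dt$. Next rescale $(t,x)$ and $w$ to make $\alpha_1=\alpha_2=1$. Finally add a multiple of $t$ to $y$ to make $G^{xi}=0$ on $\dB$. These changes preserve (1)--(3).

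On $\dB$ we now have $G^{tx}=-\gamma$, where $\gamma:=G^{tt}$, and $(G^{ik})$ is negative definite. In the variables $(t,w,y)$ the system \eqref{eq:ql} is
\begin{equation}\label{eq:unf}
x^*_w\,(U^*_t+A^iU^*_i-S)+(A^x-x^*_t-x^*_iA^i)U^*_w=0.
\end{equation}
By continuity it holds to infinite order on $\dB$. Let $R=\p_wU^*|_{\dB}$. Evaluating \eqref{eq:unf} and its $w$-derivative on $\dB$, and using \eqref{eq:id1} and $G^{xx}=G^{tt}\lambda_0\lambda_2$, we find there
\begin{equation}\label{eq:R}
R=\kappa_0\varrho\quad\text{with }\kappa_0(y)\ne0,\qquad \p_U\lambda_0\cdot R=-1,\qquad \p_UG^{xx}\cdot R=2\gamma.
\end{equation}
Since $\Cb$ has speed $-2$ at $\dB$, we have $\underline t=-w^3/2+O(w^4)$. Hence $\Cb$ is a graph $x=-2t+\underline\varphi(t,y)$, where $\underline\varphi=O(t^{4/3})$ is a smooth function of $(t^{1/3},y)$.

For small $t>0$ and $|x|\le t^{3/2}/4$ the equation $x^*(t,w,y)=x$ has three roots. The largest lies in the maximal development and gives the state ahead, $U_-(z)$. The smallest, which we call $w(z)$, is defined for $-3t\le x\le t^{3/2}/4$. We set
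\[
\Ub(z)=U^*(t,w(z),y).
\]
Rescaling $(t,w,x)$ with the weights $(2,1,3)$ and using the implicit function theorem, we get
\begin{equation}\label{eq:w}
|w|\simeq t^{1/2}+|x|^{1/3},\qquad |\p_t^k\p_x^l\p_y^\alpha w|\lesssim|w|^{1-2k-3l}.
\end{equation}
The same holds for the largest root. Put
\[
\Gamma(z,V)=S(z,\Ub+V)-A^\mu(z,\Ub+V)\p_\mu\Ub,
\]
so that $\Ub+V$ solves \eqref{eq:ql} if and only if $A^\mu\p_\mu V=\Gamma$. The function $\Gamma(z,0)$ vanishes on $\Cb$ and in its past. By \eqref{eq:unf} and \eqref{eq:w} it is $O(t^\infty)$, with all its derivatives.

\subsection{Shock Development Problem}
Fix a small $\varepsilon>0$ and a constant $c_*$ larger than all propagation speeds in $y$. Let
\[
\Omega_T=\{0<t\le T,\ |y|\le\varepsilon-c_*t\},\qquad
\mathcal D_T=\{(t,y)\in\Omega_T,\ -2t+\underline\varphi\le x\le\varphi\}.
\]
The problem is the following.

\medskip
\emph{For some $T>0$ find a function $\varphi$ on $\Omega_T$ with $\varphi(0,y)=0$, and a solution $U$ of \eqref{eq:cons} in $\mathcal D_T$, such that $U=\Ub$ on $\Cb$ and \eqref{eq:RH} holds on $\K$ with the state ahead $U_-$. The shock is to satisfy the determinism condition: it is acoustically spacelike for $U_-$ and timelike for $U$.}
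\medskip

We call a solution \emph{admissible} if $\varphi$ is Lipschitz, $U$ is locally Lipschitz on $\mathcal D_T$, and uniformly as $t\to0$
\begin{equation}\label{eq:adm}
\p\varphi=o(t^{1/2}),\qquad \p(U-\Ub)=o(t^{-1/2}).
\end{equation}
This notion does not depend on the extension of $x^*,U^*$, which affects $\Ub$ only to infinite order. Nor does it depend on the normalized coordinates. Indeed two choices of $t$ are comparable in the wedge, and two choices of $x$ are proportional up to $O(t^2+x^2)$.

\subsection{Reduction to a Fixed Domain}
For $j=0,1,2$ let $\chi_j(r)$ be a smooth function equal to $1$ for $|r-j|\le1/8$ and to $0$ for $|r-j|\ge1/4$. We parametrize $\mathcal D_T$ by $(t,y)\in\Omega_T$ and $r\in[0,2]$ through
\[
x=\Psi(t,r,y):=-rt+\chi_0\varphi+\chi_1\Theta+\chi_2\underline\varphi.
\]
Here $\Theta(t,r,y)$, defined for $r\in I=[\frac12,\frac32]$, is a new unknown. From now on $V=U-\Ub$ is regarded as a function of $(t,r,y)$. Subscripts denote derivatives in these variables, and $D=(\p_t,\p_y)$ at fixed $r$ denotes the \emph{tangential} derivatives. Coefficients are evaluated at $z=(t,\Psi,y)$, $U=\Ub+V$, $\eta=\Psi_y$. We impose the gauge condition
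\begin{equation}\label{eq:gauge}
n:=\Theta_t-\lambda_1-1=0\qquad(r\in I),
\end{equation}
and write the equations of motion as
\begin{equation}\label{eq:V}
\LL V:=V_t+A^iV_i+\Psi_r^{-1}\M V_r=\Gamma,\qquad \M:=A^x-\Psi_t-\Psi_iA^i+\chi_1n.
\end{equation}
We always require $V=0$ at $r=2$. The eigenvalues of $\M$ are $m_j=\lambda_j-\Psi_t+\chi_1n$. Whether or not \eqref{eq:gauge} holds, they satisfy
\begin{equation}\label{eq:mj}
m_1=r-1\ \text{ for }|r-1|\le\tfrac18,\qquad m_2=0\ \text{ at }r=2.
\end{equation}
The first of these identities is the reason for including the term $\chi_1n$. We have to solve \eqref{eq:RH}, \eqref{eq:gauge}, \eqref{eq:V} for the triple $u=(V,\varphi,\Theta)$.

\section{Solution to Infinite Order}\label{sec:formal}

\subsection{Setup of the Iteration Scheme}
In this section functions need only be defined for small $t$. Let $\varpi(t,r)$ be the positive root of $\varpi^3=t(r+\varpi)$, and let $m=r+\varpi$. Thus $-\varpi$ is the smallest root of $w^3-tw=-rt$, and $t^{1/2}\le\varpi\lesssim t^{1/3}$.

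We write $f=O_*(\omega)$ if $|(t\p_t)^k\p_y^\alpha f|\le C_{k\alpha}\,\omega$ for all $k,\alpha$. We write $f=O_1(\omega)$ if in addition $mf_r=O_*(\omega)$. For example $\varpi=O_1(\varpi)$ and $m=O_1(m)$. A function is \emph{flat} if it is $O_*(t^q)$ for every $q$.

Let $L_j^\circ(y)$ be the value of $L_j$ on $\dB$ at $\eta=0$, and let $L^\circ_\perp=(L_1^\circ,L_2^\circ)$. We say that $u$ has \emph{order} $q$ if $V|_{r=2}=0$ and
\[
L_0^\circ V=O_1(t^q),\qquad L^\circ_\perp V,\ \Theta=O_1(t^{q+1/8}),\qquad\varphi=O_*(t^{q+7/8}).
\]
The exponents are staggered so that all couplings between the components become small. With $\rho=L_\perp^\circ\hat R/L_0^\circ\hat R$, the residual $\N(u)$ of \eqref{eq:V}, \eqref{eq:Hug}, \eqref{eq:gauge} has the components
\begin{gather*}
\N_j=tL_j(\LL V-\Gamma)\quad(j=0,1,2),\\
\N_3=L_\perp^\circ[U]-\rho L_0^\circ[U],\qquad \N_4=t(\varphi_t-\sigma),\qquad\N_5=tn.
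\end{gather*}
We say that a residual has order $q$ if
\[
\N_0=O_*(t^q),\quad\N_3=O_*(t^{q+1/8}),\quad\N_4=O_*(t^{q+7/8}),\quad\N_5=O_1(t^{q+1/8}),
\]
and if, for $j=1,2$,
\begin{equation}\label{eq:hardy}
\N_j=f_j(t,y)+(r-j)h_j,\qquad f_j,\ mh_j=O_*(t^{q+3/16}),\qquad f_2=0.
\end{equation}
A function which is $O_1(t^{q+3/16}/m)$, and which vanishes at $r=2$, has the form \eqref{eq:hardy} for both values of $j$.

The model operator $\N^\circ$ is defined, with $W_j=L_j^\circ V$, by
\begin{gather*}
\N^\circ_0=\Big(t\p_t-m\p_r-\frac{t}{3\varpi^2-t}\Big)W_0,\qquad \N^\circ_j=\big(t\p_t-(r-j)\p_r\big)W_j\quad(j=1,2),\\
\N_3^\circ=(W_1,W_2)|_{r=0},\qquad\N_4^\circ=t\varphi_t+\tfrac12\varphi,\qquad\N_5^\circ=t\Theta_t.
\end{gather*}

\begin{lemma}\label{lem:model}
For every right hand side of order $q>1$ the model system has a solution of order $q$. It is unique among triples of order greater than $1$.
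\end{lemma}

\begin{proof}
The components decouple, and uniqueness follows by integrating along characteristics. The equations for $\varphi$ and $\Theta$ are integrated from $t=0$.

Along the characteristics of $\N_0^\circ$ the function $\varpi$ is constant. The solution with right hand side $h_0$ is therefore
\[
W_0(t,r)=\int_r^2\frac{3\varpi^2-t'}{3\varpi^2-t}\,h_0(t',r')\,\frac{dr'}{r'+\varpi},\qquad t'=\frac{\varpi^3}{r'+\varpi},\quad\varpi=\varpi(t,r).
\]
Here $t'\le t\le\varpi^2$ and $dr'/(r'+\varpi)=-dt'/t'$. All $t\p_t$-derivatives of the first fraction, of $\log t'$ and of $\log(r'+\varpi)$ are bounded. Hence $W_0=O_*(t^q)$, and the equation gives the same bound for $m\p_rW_0$.

For $j=1,2$ write $W_j=\int_0^tf_j\,dt'/t'+(r-j)\xi$. Then $t\xi_t-(r-j)\xi_r-\xi=h_j$. Followed backwards from a point with $r\ne j$, the characteristic $t(r-j)=\mathrm{const}$ reaches $r=0$ or $r=2$ at some time $t_0$. There $\xi$ is prescribed and is $O_*(t_0^{q+1/8})$. Thus
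\[
\xi(t,r)=\frac t{t_0}\,\xi\big|_{t_0}+\int_{t_0}^t\frac t{t'}\,h_j(t',r')\,\frac{dt'}{t'},\qquad t'=t\,\frac{r-j}{r'-j}.
\]
This formula commutes with $t\p_t$ and $\p_y$. The factor $1/m$ in the bound for $h_j$ matters only near $r'=0$. There it contributes $O(|\log t_0|)$, which is absorbed by the spare power $t_0^{1/16}$. As $q>1$, we get $\xi=O_*(t^{q+1/8})$. Finally $\p_rW_j=t\xi_t-h_j$, so $W_j=O_1(t^{q+1/8})$.
\end{proof}

For $u$ of order $9/8$ we have $\Psi+rt=O_1(t^{1/4}\varpi^3)$. From \eqref{eq:R}, \eqref{eq:w} and \eqref{eq:mj} we obtain
\begin{equation}\label{eq:coef}
\begin{gathered}
w=-\varpi\big(1+O_1(t^{1/4})\big),\qquad\p_xw=\frac{1+O_1(t^{1/4})}{3\varpi^2-t},\qquad\lambda_0=-w+O_1(\varpi^2),\\
\Psi_r=-t\big(1+O_*(t^{1/4})\big),\qquad L_j=L_j^\circ+O_1(\varpi),\\
m_0=m\big(1+O_*(t^{1/4})\big),\qquad m_j=(r-j)\big(1+O_*(t^{1/4})\big)\quad(j=1,2).
\end{gathered}
\end{equation}
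For the last relation note that $m_j-(r-j)$ is $O_1(t^{1/3})$ and vanishes at $r=j$. Furthermore
\begin{equation}\label{eq:dG}
\p_V\Gamma\cdot Y=-\p_xw\,(\p_UA^x\cdot Y)R+O_1(\varpi^{-1})Y,
\end{equation}
with $\p_UA^x$ evaluated on $\dB$.

\begin{lemma}\label{lem:init}
If $u=(0,\varphi,\Theta)$ has order $9/8$, then so has $\N(u)$. Moreover $\N_3=O_*(t^{3/2})$, and $\N_0,\N_1,\N_2$ satisfy the bounds of every order.
\end{lemma}

\begin{proof}
The last claim follows from the properties of $\Gamma(z,0)$. Since $\varphi=O_*(t^2)$, the two roots on $\K$ are $w_\pm=\mp t^{1/2}+O_*(t)$. Hence $[U]=(w_+-w_-)R+O_*(t^{3/2})$, and $\frac12(U_++U_-)$ differs from its value on $\dB$ by $O_*(t)$. The functions $\sigma$ and $\rho$ are symmetric in $U_\pm$ and vanish on $\dB$, so they are $O_*(t)$. As $L_\perp^\circ R=0$, this gives the bounds for $\N_3$ and $\N_4$. The bound for $\N_5$ follows from $\lambda_1+1=O_1(t^{1/3})$.
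\end{proof}

\subsection{Inductive Step}

\begin{lemma}\label{lem:step}
If $u$ has order $9/8$ and $\dot u$ has order $q\ge9/8$, then $\N(u+\dot u)-\N(u)-\N^\circ\dot u$ has order $q+1/16$. Its component of index $0$ is $O_*(t^{q+1/8})$.
\end{lemma}

\begin{proof}
Consider first $j=0,1,2$. The quantities $\dot V/m$, $\dot\varphi/\varpi^3$, $\dot\varphi_t/m$ and $\dot\Theta/t$ are all $O_1(t^{q-7/8})$. So, in passing from $u$ to $u+\dot u$, the matrices $L_j$, $A^i$ and $\varpi^2\p_V\Gamma$ change by $O_1(t^{q-7/8})$. Using \eqref{eq:mj}, we see that $\Psi_r$ and the $m_j$ change by factors $1+O_*(t^{q-7/8})$. These changes multiply $V=O_1(t^{9/8})$ or its derivatives. In the terms containing derivatives of $\dot V$ we use \eqref{eq:coef}. It follows that the change in $\N_j$ is the first order part of $\N^\circ_j\dot u$ plus
\[
-tL_j\,\p_V\Gamma\cdot\dot V+O_1(t^{q+1/4})+m_j\,O_*(t^{q+1/4}/m),
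\]
where the first two terms vanish at $r=2$. Since $t/\varpi^2=\varpi/m$, the first term is $O_1(t^{q+1/3}/m)$. This proves the claim for $j=1,2$. For $j=0$ we have on $\dB$, by \eqref{eq:R},
\[
L_0^\circ(\p_UA^x\cdot\dot V)R=(\p_U\lambda_0\cdot\dot V)\,L_0^\circ R=-L_0^\circ\dot V+O(|L_\perp^\circ\dot V|).
\]
By \eqref{eq:dG} the first term is then the zeroth order part of $\N_0^\circ\dot u$, up to $O_*(t^{q+1/8})$.

On $\K$ the two branches have $x$-derivative $R/2t+O_*(t^{-1/2})$. So $U_+$ changes by $\dot V+R\dot\varphi/2t+O_*(t^{q+3/8})$, and $U_-$ by $R\dot\varphi/2t+O_*(t^{q+3/8})$. Both changes are $O_*(t^{q-1/8})$, while $\rho$ and $[U]$ are $O_*(t^{1/2})$. Hence $\N_3$ changes by $L_\perp^\circ\dot V+O_*(t^{q+3/8})$. Since $\p\sigma/\p U_\pm=\frac12\p_U\lambda_0+O_*(t^{1/2})$, the speed $\sigma$ changes by $-\dot\varphi/2t+O_*(t^q)$. This proves the claim for $\N_4$. Finally, on $I$ the function $t\lambda_1$ changes by $O_1(t^{q+1}+t^{1/3}t^{q+1/8})$.
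\end{proof}

\begin{proposition}\label{prop:app}
There is a triple $u^{\mathrm{app}}$ of order $9/8$ whose residual has every order.
\end{proposition}

\begin{proof}
Start with $u_0=0$ and solve $\N^\circ(u_{l+1}-u_l)=-\N(u_l)$. By the three lemmas, $\N(u_l)$ and $u_{l+1}-u_l$ have order $q_l=9/8+l/16$. As in Borel's lemma, sum the differences after cutting them off to sufficiently short time intervals. The sum $u^{\mathrm{app}}$ differs from each $u_l$ by a triple of order $q_l$. Since $\N^\circ$ lowers the order by at most $1/16$, Lemma \ref{lem:step} shows that $\N(u^{\mathrm{app}})$ has order $q_l-1/16$ for every $l$.
\end{proof}

\section{Solution of the Linearized Problem}

\subsection{Function Spaces}
Let $M\ge3$ be a constant, to be fixed in Section \ref{sec:tame}. For functions on $\Omega_T$ with values in a Banach space $\mathbb B$ define
\[
\|f\|_k=\max_{|\alpha|\le k}\ \sup_{\Omega_T}\ t^{2|\alpha|-Mk}\,|D^\alpha f|_{\mathbb B}.
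\]
All these norms are finite exactly when $f$ is flat. We denote the space of such functions by $\mathcal S(\mathbb B)$. The space $\mathbb B$ will be finite dimensional or a space of functions of $r$. \emph{All constants below are independent of $T$, provided $T$ is small.}

Near a point $(t,y)$, the quantity in the definition is $t^{-Mk}$ times the $C^k$ norm on a ball of radius $t^2$, rescaled to unit size. The usual interpolation inequalities, and Moser's estimates for products and compositions, therefore hold. A tangential derivative or a fixed negative power of $t$ costs a fixed shift of the index $k$.

We put $u=u^{\mathrm{app}}+v$, where
\[
v\in\mathcal S\big(\{V\in W^{1,\infty}(0,2):V(2)=0\}\times\mathbb R\times W^{1,\infty}(I)\big),\qquad\|v\|_\nu\le1.
\]
The integer $\nu\ge10$ may be increased finitely many times. The bounds \eqref{eq:coef}, \eqref{eq:dG} hold uniformly in $v$ and $M$ as far as two tangential derivatives are concerned.

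The derivative $V_r$ is merely bounded. To be able to differentiate it once more, we replace it by the value which the equation predicts. Let $E=V_t+A^iV_i-\Gamma$. This is Lipschitz in $r$ and vanishes at $r=2$. Let $f(t,y)$ be the unique vector in the $\lambda_1$-eigenspace of $A^x(o)$ such that $L_1(E-f)=0$ at $r=1$. By \eqref{eq:coef} there is a unique $P$, bounded in $r$, such that
\begin{equation}\label{eq:P}
E+\M P=\chi_1f.
\end{equation}
The functions $\M P$ and $L_0P$ are Lipschitz in $r$. So is $L_jP$ away from $r=j$, for $j=1,2$. Define
\[
\PP(v)=(e,f,n,g),\qquad e=V_r-\Psi_rP,\qquad g=[F^x]-\varphi_a[F^a].
\]
A zero of $\PP$ solves \eqref{eq:RH}, \eqref{eq:gauge}, \eqref{eq:V}. We measure $e$ in $\mathcal S(L^\infty)$ and $n$ in $\mathcal S(W^{1,\infty})$. By Proposition \ref{prop:app} and the form \eqref{eq:hardy} of the residual, $\PP(0)$ is flat.

The map $\PP$ is built from derivatives, traces, products, compositions with functions obeying \eqref{eq:w}, division by functions bounded below by a power of $t$, and the bounded maps $h\mapsto(h-h|_{r=j})/(r-j)$ from $W^{1,\infty}$ to $L^\infty$. It is therefore smooth, and for $\|v\|_{2\nu}\le1$
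\begin{equation}\label{eq:Ptame}
\|\PP(v)\|_k\le C_k(1+\|v\|_{k+\nu}),\quad\|\PP'(v)h\|_\nu\le C\|h\|_{2\nu},\quad\|\PP''(v)(h,h)\|_\nu\le C\|h\|_{2\nu}^2.
\end{equation}
For the same reason every coefficient $c(v)$ of the linear equations below satisfies
\begin{equation}\label{eq:ctame}
\|c(v)-c(0)\|_k\le C_k\|v\|_{k+\nu}.
\end{equation}

\subsection{The Linearized Equations}
Dots now denote first variations, and $\psi=\dot\Psi=\chi_0\dot\varphi+\chi_1\dot\Theta$. The variation of \eqref{eq:P} is
\begin{equation}\label{eq:lin0}
\dot E+\dot\M P+\Psi_r^{-1}\M(\dot V_r-\psi_rP-\dot e)=\chi_1\dot f.
\end{equation}
Given $\dot u$, this equation determines $\dot f$ (apply $L_1$ and let $r\to1$) and then $\dot e$. It is thus equivalent to the first two components of $\PP'(v)\dot u=(\dot e,\dot f,\dot n,\dot g)$.

Regard $\mathcal G=A^i(V_i-\Psi_iP)+A^xP-\Gamma$ as a function of $(z,V)$, with $V_i-\Psi_iP$ and $P$ held fixed. Put
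\[
K=\p_V\mathcal G,\qquad k_1=\LL P+KP+\p_x\mathcal G.
\]
Here and below $\M h_r$ means $(\M h)_r-\M_rh$. In terms of Alinhac's good unknown $Y=\dot V-\psi P$, the linearized problem becomes
\begin{align}
\LL Y+KY&=H,\qquad H:=\chi_1(\dot f-\dot nP)+\Psi_r^{-1}\M\dot e-k_1\psi,\label{eq:lin1}\\
(\F^x-\varphi_a\F^a)Y-[F^a]\dot\varphi_a+k_0\dot\varphi&=\dot g\qquad(r=0),\label{eq:lin2}\\
\dot\Theta_t+\chi_1c_1^i\dot\Theta_i-k_2\dot\Theta&=\p_U\lambda_1\cdot Y+\dot n\qquad(r\in I).\label{eq:lin3}
\end{align}
The coefficients are
\begin{gather*}
k_0=(\F^x-\varphi_a\F^a)_+(\p_x\Ub+P)-(\F^x-\varphi_a\F^a)_-\,\p_xU_-+O(1),\\
k_2=\chi_1\big(\p_U\lambda_1\cdot(\p_x\Ub+P)+\p_x\lambda_1\big).
\end{gather*}
We have $P=O(t^{1/8}/m)=O(t^{-3/8})$ and $\M_r=O(1)$. By \eqref{eq:P}, $\M P=O(t^{1/8})$ and $(\M P)_r=O(t^{-3/8})$. Therefore
\begin{equation}\label{eq:ksize}
K=-\p_V\Gamma+O(t^{-3/8}),\qquad k_1=O(t^{-11/8}),\qquad k_2=O(t^{-2/3}).
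\end{equation}
On $\K$ the two branches have $t$-derivatives $\mp R/2t^{1/2}+O(1)$. We express their $x$-derivatives through \eqref{eq:ql}. With $\kappa=-2\kappa_0t^{1/2}$ this gives
\begin{equation}\label{eq:bsize}
[F^a]=\kappa\,\F^a\varrho+O(t),\qquad k_0=-\p_t\kappa\,\F^t\varrho+O(1).
\end{equation}

\subsection{Energy Estimate}
Let $\|\cdot\|$ and $|\cdot|_\K$ denote the $L^2$ norms on $\mathcal D_T$ and on $\K$ for the measures $t^{-2N}dt\,dx\,dy$ and $t^{-2N}dt\,dy$. Linear equations are understood to hold across $\Cb$, with unknowns and sources extended by zero to its past. Set
\[
\mathcal E(Y,\dot\varphi)=N\|t^{-1/2}Y\|^2+|t^{1/4}Y|_\K^2+|t^{1/2}D\dot\varphi|_\K^2+|t^{-3/4}\dot\varphi|_\K^2.
\]

\begin{proposition}\label{prop:energy}
Let $N\ge1/2$. For arbitrary $H$ and $\dot g$ for which the right hand side below is finite, the problem \eqref{eq:lin1}, \eqref{eq:lin2} has exactly one solution with $\mathcal E<\infty$. It satisfies
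\begin{equation}\label{eq:energy}
\mathcal E(Y,\dot\varphi)\le C\big(N^{-1}\|t^{1/2}H\|^2+|t^{-1/4}\dot g|_\K^2\big).
\end{equation}
The constant $C$ and the required smallness of $T$ do not depend on $N$.
\end{proposition}

We use two classical facts, for data vanishing near $t=0$. First, a symmetric hyperbolic system with a noncharacteristic boundary and a maximal strictly dissipative boundary condition has, for $L^2$ data, a unique $L^2$ solution, and this has an $L^2$ trace \cite{LP,BS}. Second, consider a wave equation with a timelike boundary. Prescribe either Dirichlet data in $H^1$, or in $L^2$ the conormal derivative plus a timelike tangential derivative of dissipative sign. Then there is a unique solution of finite energy, and its gradient has an $L^2$ trace; see \cite[Section 24.1]{Ho} and \cite{Sa}. In each case the energy identities hold. They involve only the Lipschitz norms of the principal coefficients, so these facts extend to Lipschitz coefficients by approximation and Friedrichs' lemma. No condition is needed on the top and lateral boundaries of $\mathcal D_T$, which are spacelike.

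\begin{proof}
It suffices to treat data and solutions which vanish near $t=0$. Existence in general follows by density. For uniqueness, cut a solution off at $t\simeq\delta$. This creates errors $O(|Y|/t)$ and $O(t^{-1/2}|\dot\varphi|)$, whose contributions to \eqref{eq:energy} tend to zero with $\delta$.

We return to spacetime coordinates, in which $\LL=A^\mu\p_\mu+\chi_1n\,\p_x$, with $n$ and $\p_xn$ of size $O(t^2)$. We then replace $x$ by $x-\varphi$, transforming $\beta$ as a one-form, so that $\K=\{x=0\}$. Since $D\varphi=O(t)$ and $D^2\varphi=O(1)$, this changes $K$ by a bounded matrix and preserves \eqref{eq:bsize}. In this proof subscripts denote derivatives in these coordinates, and $o(1)$ refers to $T\to0$. By \eqref{eq:coef}, \eqref{eq:dG}, \eqref{eq:ksize},
\begin{equation}\label{eq:bg}
\begin{gathered}
U_x=w_xR+O(t^{-1/2}),\qquad U_t=-\varpi w_xR+o(t^{-1/2}),\qquad U_y=O(1),\\
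KY=w_x(\p_UA^x\cdot Y)R+O(t^{-1/2})Y,\qquad0<w_x\le\frac{1+o(1)}{2t}.
\end{gathered}
\end{equation}
As $\varpi w_x=O(t^{-1/2})$, a smooth function of $(z,U)$ which multiplies $w_x$ may be evaluated on $\dB$, with an error $O(t^{-1/2})$.

\smallskip
\emph{Step 1: the dissipative problem.} Consider
\begin{equation}\label{eq:Z}
\LL Z+KZ=H',\qquad \F^xZ\equiv g'\pmod{\mathbf b}\quad\text{on }\K.
\end{equation}
Let $Z^\perp$ be the class of $Z$ modulo $\varrho$. By \eqref{eq:id3} the boundary condition prescribes $Z^\perp$. On $\K$ the matrix $A^x$ is invertible and has exactly one positive eigenvalue, namely $t^{1/2}(1+o(1))$. The corresponding eigenvector is $\varrho+O(t^{1/2})$. Hence
\[
\langle\A^xZ,Z\rangle\ge ct^{1/2}|Z|^2-Ct^{-1/2}|g'|^2\quad\text{on }\K,
\]
and the boundary condition is maximal and strictly dissipative.

The interior term of the energy identity is $\langle(\p_\mu\A^\mu-2\A^tK)Z,Z\rangle$. Up to $O(t^{-1/2})|Z|^2$ it is $w_x$ times a quadratic form evaluated on $\dB$. There $A^xR=0$, and $\langle\A^t(\p_UA^x\cdot R)R,R\rangle=-\langle\A^tR,R\rangle$ by \eqref{eq:R}. So the value of this form at $R$ is $(-1+2)\langle\A^tR,R\rangle$. The interior term is therefore at most
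\[
\tfrac54w_x\langle\A^tZ,Z\rangle+Cw_x|Z^\perp|^2+Ct^{-1/2}|Z|^2.
\]
On $\dB$ the matrix $\A^x$ is negative semidefinite with kernel $\mathbb R\varrho$. Thus
\[
\p_\mu w\,\langle\A^\mu Z,Z\rangle\le-cw_x|Z^\perp|^2+Ct^{-1/2}|Z|^2.
\]
For a large fixed $\Lambda$, the bounded weight $e^{\Lambda w}$ consequently removes the term in $Z^\perp$. What is left is at most $\frac3{4t}\langle\A^tZ,Z\rangle$. Since $2N\ge1$, the energy identity with the weight $t^{-2N}e^{\Lambda w}$ gives
\begin{equation}\label{eq:D}
N\|t^{-1/2}Z\|^2+|t^{1/4}Z|_\K^2\le C\big(N^{-1}\|t^{1/2}H'\|^2+|t^{-1/4}g'|^2_\K\big).
\end{equation}

\smallskip
\emph{Step 2: the oblique problem.} Let $\p_\mu(G^{\mu\nu}\Phi_\nu)=0$. Define
\[
X=\p_t+\tfrac12t^{1/2}\p_x,\qquad Q^\mu=G^{\mu\nu}\Phi_\nu\,X\Phi-\tfrac12X^\mu G(d\Phi,d\Phi).
\]
We have $G^{xx}=-2\gamma\varpi(1+o(1))$, $G^{xt}=-\gamma+o(1)$ and $G^{xi}=O(\varpi)$. It follows that
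\[
Q^t=(1+o(1))\Big(\tfrac12\gamma\Phi_t^2-\tfrac12G^{ik}\Phi_i\Phi_k+\gamma\big(\varpi-\tfrac12t^{1/2}\big)\Phi_x^2\Big)\simeq\Phi_t^2+|\Phi_y|^2+\varpi\Phi_x^2.
\]
In particular $X$ is timelike, so the fluxes through the spacelike boundaries are nonnegative. Next,
\[
\p_\mu Q^\mu=\tfrac14t^{-1/2}G^{t\nu}\Phi_\nu\Phi_x-\tfrac12(XG^{\mu\nu})\Phi_\mu\Phi_\nu.
\]
By \eqref{eq:bg} and \eqref{eq:R} we have $XG=O(t^{-1/2})$ and $XG^{xx}=-2\gamma(\varpi-\frac12t^{1/2})w_x+o(t^{-1/2})$. Hence
\[
\p_\mu Q^\mu=\gamma\Big(\big(\varpi-\tfrac12t^{1/2}\big)w_x-\tfrac14t^{-1/2}\Big)\Phi_x^2+o(t^{-1})Q^t\le\frac{1+o(1)}{2t}\,Q^t.
\]
On $\K$ we have $\varpi=t^{1/2}$. With $\Pi^2=\Phi_t^2+t^{1/2}|\Phi_y|^2+t\Phi_x^2$ we find there
\begin{align*}
Q^x&=\tfrac12\gamma t\Phi_x^2-\gamma(\Phi_t+t^{1/2}\Phi_x)^2-\tfrac14t^{1/2}G^{ik}\Phi_i\Phi_k+o(1)\Pi^2,\\
B\Phi&=-2\gamma(\Phi_t+t^{1/2}\Phi_x)+o(1)\Pi.
\end{align*}
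Thus $Q^x\ge c\Pi^2-C|B\Phi|^2$. We integrate with the weight $t^{-2N-1/2}$ and use Hardy's inequality in $t$ on $\K$. The result is
\begin{equation}\label{eq:O}
\mathcal I(\Phi):=N\int_{\mathcal D_T}t^{-2N-3/2}Q^t+|t^{-1/4}\Pi|_\K^2+|t^{-5/4}\Phi|^2_\K\le C|t^{-1/4}B\Phi|_\K^2.
\end{equation}
The operator $B$ is the sum of the conormal derivative $G^{x\mu}\p_\mu$ and of the past-directed timelike tangential field $G^{xa}\p_a$. This is the dissipative sign, so $B\Phi$ can be prescribed.

\smallskip
\emph{Step 3: the splitting.} We write
\begin{equation}\label{eq:split}
Y=Z+\chi_0\,(d\Phi,0),\qquad\p_\mu(G^{\mu\nu}\Phi_\nu)=0,\qquad\Phi|_\K=-\kappa\dot\varphi.
\end{equation}
Since the Dirichlet problem is uniquely solvable, pairs $(Y,\dot\varphi)$ correspond bijectively to pairs $(Z,\Phi)$. We now derive the equations for the latter.

On the support of $\chi_0$, \eqref{eq:id1} and \eqref{eq:bg} give, up to $O(t^{-1/2})|d\Phi|$,
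\[
\F^t\LL(d\Phi,0)=-\kappa_0w_x\frac{\p G^{x\nu}}{\p\beta_x}\Phi_\nu\,\mathbf b,\qquad
\F^tK(d\Phi,0)=\kappa_0w_x\frac{\p G^{xx}}{\p\beta_\nu}\Phi_\nu\,\mathbf b.
\]
For the second formula differentiate the identity $\F^tA^x\varrho=G^{xx}\mathbf b$ with respect to $U$. The two expressions cancel, because $G$ is a Hessian. On the support of $d\chi_0=O(1/t)$ we have $\varpi\simeq t^{1/3}$, so there $|d\Phi|^2\lesssim t^{-1/3}Q^t$. Therefore $Z$ satisfies the first equation in \eqref{eq:Z}, where $H'-H$ is linear in $\Phi$ and
\[
\|t^{1/2}(H'-H)\|^2\le CT^{1/6}\,\mathcal I(\Phi).
\]

On $\K$, \eqref{eq:bsize} gives $-[F^a]\dot\varphi_a+k_0\dot\varphi=\Phi_a\F^a\varrho+O(t|D\dot\varphi|+|\dot\varphi|)$. By \eqref{eq:id2} the condition \eqref{eq:lin2} becomes
\begin{equation}\label{eq:bc}
\F^xZ+(B\Phi)\,\mathbf b=g',\qquad|t^{-1/4}(g'-\dot g)|_\K^2\le CT^{1/2}\,\mathcal I(\Phi),
\end{equation}
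with $g'-\dot g$ linear in $\Phi$. Modulo $\mathbf b$ this is the boundary condition in \eqref{eq:Z}. Its remaining component prescribes $B\Phi$. Since $\F^x\varrho=O(t^{1/2})$, the prescribed value is $O(|g'|+t^{1/2}|Z|)$.

Given $\Phi$, form $H'$ and $g'$ and solve \eqref{eq:Z} for $Z$. Then solve the oblique problem with the datum just found. By \eqref{eq:D} and \eqref{eq:O}, the linear part of this affine map multiplies $\mathcal I$ by at most $CT^{1/6}$. For small $T$ it has a unique fixed point. The same two estimates bound $\mathcal I(\Phi)$ and the left hand side of \eqref{eq:D} by the right hand side of \eqref{eq:energy}. By \eqref{eq:split} these two quantities control $\mathcal E(Y,\dot\varphi)$.
\end{proof}

We now include $\dot\Theta$ and the term $k_1\psi$ in $H$. The energy estimate for \eqref{eq:lin3} and the bounds \eqref{eq:ksize} give
\begin{gather*}
N\|t^{-3/2}\dot\Theta\|^2\le CN^{-1}\|t^{-1/2}(Y,\dot n)\|^2,\\
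\|t^{1/2}k_1\psi\|^2\le CT^{3/4}\big(|t^{-3/4}\dot\varphi|_\K^2+\|t^{-3/2}\dot\Theta\|^2\big).
\end{gather*}
By a Neumann series the system \eqref{eq:lin1}--\eqref{eq:lin3} is uniquely solvable for any given $H_0=H+k_1\psi$, $\dot g$ and $\dot n$. The solution satisfies
\begin{equation}\label{eq:full}
\mathcal E(Y,\dot\varphi)+N\|t^{-3/2}\dot\Theta\|^2\le C\big(N^{-1}\|t^{1/2}H_0\|^2+N^{-1}\|t^{-1/2}\dot n\|^2+|t^{-1/4}\dot g|_\K^2\big).
\end{equation}

\subsection{Higher Order Estimates}\label{sec:tame}
Let $\zeta=(\dot e,\dot f,\dot n,\dot g)$ be flat. We call a function depending linearly on $\zeta$ \emph{tame in $\mathbb B$} if its norms in $\mathcal S(\mathbb B)$ are bounded, for all $k$, by
\begin{equation}\label{eq:tame}
C_k\big(\|\zeta\|_{k+\nu}+\|v\|_{k+\nu}\|\zeta\|_\nu\big).
\end{equation}

\begin{lemma}\label{lem:tan}
If $M$ is large enough, then $Y$ and $\dot\Theta$ are tame in $L^2$, and $\dot\varphi$ is tame.
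\end{lemma}

\begin{proof}
Put $W_j=L_jY$. Then \eqref{eq:lin1} reads
\begin{equation}\label{eq:W}
W_t+\tilde A^iW_i+\Psi_r^{-1}\operatorname{diag}(m_j)W_r+\tilde KW=LH,\qquad\tilde A^i=LA^iL^{-1},\quad\tilde K=O(1/t).
\end{equation}
Let $d_0=1$, $d_1=r-1$, $d_2=r-2$ and $b_j=d_j\Psi_r/m_j$. Multiply the $j$-th block of \eqref{eq:W} by $b_j$, apply $D^\alpha$ with $|\alpha|=l$, and divide by $b_j$. The normal derivative has become $d_j\p_r$, which commutes with $D^\alpha$. So only tangential derivatives occur in the commutators. Apply $D^\alpha$ also to \eqref{eq:lin2} and \eqref{eq:lin3}, written in terms of $W$. Then $(L^{-1}D^\alpha W,D^\alpha\dot\varphi,D^\alpha\dot\Theta)$ solves \eqref{eq:lin1}--\eqref{eq:lin3} with additional sources. For $l\le k$ we apply \eqref{eq:full} to it with
\[
N=M+Mk-2l.
\]
Let $\mathcal E_{k,l}^2$ be the maximum over $|\alpha|=l$ of the left hand side, and let $\mathcal E_k=\max_{l\le k}\mathcal E_{k,l}$.

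By \eqref{eq:coef}, $|Db_j|\le C|b_j|/t$. The commutators of top order in \eqref{eq:W} and \eqref{eq:lin3} thus consist of $O(l)$ terms of size $|D^lW|/t$ and $|D^l\dot\Theta|/t$ respectively. They are absorbed if $N\ge Cl$, where $C$ depends neither on $k$ nor on $M$. This holds for $M$ large.

Every other commutator, including those in \eqref{eq:lin2}, contains a quantity controlled at the level $l-i$ for some $i\ge1$. At that level the weight is stronger by $t^{-2i}$. We split each coefficient into its value at $v=0$ and the rest. A tangential derivative of the first part costs one power of $t$, and the boundary weights on the two sides of \eqref{eq:full} differ by at most $t^{3/4}$. So this part contributes $C_k\mathcal E_{k,l-i}$. By \eqref{eq:ctame} the second part contributes $C_k\|v\|_{i+\nu}\mathcal E_{k-i}$. Induction on $l$ gives
\[
\mathcal E_k\le C_k\Big(\|\zeta\|_{k+\nu}+\|v\|_{k+\nu}\|\zeta\|_\nu+\sum_{i=1}^k\|v\|_{i+\nu}\,\mathcal E_{k-i}\Big).
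\]
By induction on $k$ and interpolation, $\mathcal E_k$ is bounded by \eqref{eq:tame}. Sobolev's inequality in $(t,y)$ gives the lemma, with a larger $\nu$.

To justify the differentiations, take $\zeta$ vanishing near $t=0$ and pass to the limit. For such data the coefficients are smooth in $(t,y)$ on the support of the solution. Tangential mollifiers, chosen to sample only the past, commute with $d_j\p_r$. So the standard regularization argument for tangential regularity \cite{Ra} applies.
\end{proof}

To control the normal derivative we use the transport operators
\[
\mathcal T_j=\p_t+c_j^i\p_i+\Psi_r^{-1}m_j\p_r\qquad(j=1,2).
\]
In spacetime coordinates they are Lipschitz vector fields for $t>0$, and $\mathcal T_j$ is tangent to $r=j$. Let $c=O(1/t)$ be a matrix coefficient of the kind occurring above. Consider $\mathcal T_j\xi+c\xi=h$ near $r=j$, with zero inflow data. Flat $L^2$ solutions are unique, and integration along the flow gives
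\[
N\sup t^{-N}|\xi|\le C\sup t^{1-N}|h|\qquad(N\ge C).
\]
The commutation argument of Lemma \ref{lem:tan} applies to this estimate as well. Fixing $M$ large enough, we obtain:
\begin{equation}\label{eq:transport}
\text{if $h$ is tame in $L^\infty$, then so is $\xi$.}
\end{equation}
The same holds for the operator on the left of \eqref{eq:lin3}.

\begin{proposition}\label{prop:inv}
The equation $\PP'(v)\dot u=\zeta$ has a solution $\dot u=\mathcal R(v)\zeta$ whose norm $\|\dot u\|_k$ is bounded by \eqref{eq:tame}.
\end{proposition}

\begin{proof}
We must show that $\dot\Theta$ and $\dot V=Y+\psi P$ are tame in $W^{1,\infty}$, and that $\dot V=0$ at $r=2$. In this proof the words \emph{bounded} and \emph{Lipschitz} mean tame in $L^\infty$ and in $W^{1,\infty}$.

By \eqref{eq:W} and Lemma \ref{lem:tan}, $d_j\p_rW_j$ is tame in $L^2$. Hence $W_j$ is bounded away from the zero of $d_j$, and $W_0,W_1$ vanish at $r=2$. By linear degeneracy, the right hand side of \eqref{eq:lin3} involves $W$ only through $W_0$ and $W_2$. So $\dot\Theta$ is bounded. Near $r=j$ the $j$-th block of \eqref{eq:W} has the form $\mathcal T_jW_j+cW_j=h$. Here $h$ contains $H$ and the other two blocks with their tangential derivatives, so it is bounded. Cutting off in $r$ and using \eqref{eq:transport}, we see that all of $W$ is bounded.

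Now \eqref{eq:W} shows that $W_j$ is Lipschitz away from the zero of $d_j$. The coefficient $k_2$ involves $P$ only through $L_0P$ and $L_2P$. So the coefficients and the right hand side of \eqref{eq:lin3} are Lipschitz in $r$. Difference quotients in $r$ show that $\dot\Theta$ is Lipschitz. Consequently $\xi_j=L_j\dot V$ is Lipschitz away from the zero of $d_j$.

It remains to treat $\xi_j$ near $r=j$, for $j=1,2$. We claim that there is a tame function $\xi_j^0(t,y)$, with $\xi_2^0=0$, such that $\xi=\xi_j-\xi_j^0$ satisfies
\begin{equation}\label{eq:xi}
\mathcal T_j\xi+c\xi=(r-j)h,\qquad h\text{ bounded},\quad c=O(1/t).
\end{equation}
Near $r=2$ we have $\psi=0$, so $\xi_2=W_2$. The claim then follows from \eqref{eq:W}, because $L_2H=\Psi_r^{-1}m_2L_2\dot e$, while $W_0$ and $W_1$ are Lipschitz and vanish at $r=2$.

Near $r=1$ we return to \eqref{eq:lin0}. By \eqref{eq:mj} we have $L_1\M=(r-1)L_1$ for every $u$. Hence
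\[
L_1\dot\M P=\dot L_1\,(r-1-\M)P.
\]
The vector $(r-1-\M)P$ involves only $L_0P$ and $L_2P$, so it is Lipschitz in $r$. The variation $\dot L_1$ is linear in $(\dot V,\psi,\psi_y)$ with Lipschitz coefficients. Applying $L_1$ to \eqref{eq:lin0}, we thus obtain
\[
\mathcal T_1\xi_1+c\xi_1=h'+(r-1)h'',
\]
where $c$ and $h'$ are Lipschitz in $r$ and $h''$ is bounded. Let $\xi_1^0$ be the flat solution of this equation restricted to $r=1$. Subtraction gives \eqref{eq:xi}.

A cutoff in $r$ preserves the form of \eqref{eq:xi}. By \eqref{eq:transport}, the equation
\[
\mathcal T_j\xi'+\Big(c+\frac{m_j}{(r-j)\Psi_r}\Big)\xi'=h
\]
has a bounded solution, and $\xi=(r-j)\xi'$ by uniqueness. Dividing \eqref{eq:xi} by $r-j$, we conclude that $\xi_r$ is bounded.
\end{proof}

\section{Construction}

\subsection{Smoothing Operators}
We need operators $\Sigma_\theta$ on $\mathcal S(\mathbb B)$ such that, for $\theta\ge1$ and $k\le l$,
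\[
\|\Sigma_\theta f\|_l\le C_l\theta^{l-k}\|f\|_k,\qquad\|f-\Sigma_\theta f\|_k\le C_l\theta^{k-l}\|f\|_l.
\]
Extend $f$ by Seeley reflection across the lateral boundary, at fixed $t$, and across $t=T$. Decompose the extension dyadically into pieces supported in $t\simeq t_i=2^{-i}T$. Rescale $(t,y)$ by $t_i^2$ in the $i$-th piece, and call the result $f_i$. Then $\|f\|_k\simeq\sup_it_i^{-Mk}\|f_i\|_{C^k}$. Discard $f_i$ if $\theta t_i^M<1$. Otherwise apply to it a smooth Fourier cutoff at frequency $\theta t_i^M$. Scale back, multiply by a slightly larger dyadic cutoff, and sum. The two inequalities follow piece by piece from their standard versions in $C^k$.

\subsection{Convergence}
We follow Moser \cite{Mo}. Let $\theta_{l+1}=\theta_l^{3/2}$ with $\theta_0$ large. Put $v_0=0$ and
\[
v_{l+1}=v_l-\Sigma_{\theta_l}h_l,\qquad h_l=\mathcal R(v_l)\PP(v_l),\qquad\epsilon_l=\|\PP(v_l)\|_\nu.
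\]
We show by induction that $\|v_l\|_{2\nu}\le1$ and $\epsilon_l\le\theta_l^{-10\nu}$. Since $\PP(0)$ is flat, this holds for $l=0$ if $T$ is small, depending on $\theta_0$.

Suppose it holds up to $l$. Then $\|h_l\|_0\le C\epsilon_l$, so $\|v_{l+1}-v_l\|_{2\nu}\le C\theta_l^{-8\nu}$. For large $\theta_0$ the first bound therefore persists. By \eqref{eq:Ptame} and Proposition \ref{prop:inv},
\[
\|h_l\|_k\le C_k(1+\|v_l\|_{k+2\nu}),\qquad1+\|v_{l+1}\|_{k+2\nu}\le C_k\theta_l^{2\nu}(1+\|v_l\|_{k+2\nu}).
\]
As $\theta_0\cdots\theta_{l-1}\le\theta_l^2$, we get $\|h_l\|_k\le C_k'\theta_l^{5\nu}$, with $C_k'$ independent of $l$ and of $\theta_0\ge2$. Taylor's formula gives, taking $k=23\nu$,
\[
\epsilon_{l+1}\le C\|h_l-\Sigma_{\theta_l}h_l\|_{2\nu}+C\|\Sigma_{\theta_l}h_l\|_{2\nu}^2\le C\theta_l^{7\nu-k}+C\theta_l^{4\nu}\epsilon_l^2\le C\theta_l^{-16\nu}.
\]
For large $\theta_0$ this is at most $\theta_{l+1}^{-10\nu}$, which closes the induction. By interpolation $\|h_l\|_k^2\le C_k\|h_l\|_0\|h_l\|_{2k}\le C_k\theta_l^{-5\nu}$ for every $k$. Thus $v_l$ converges in all norms to a flat $v$ with $\PP(v)=0$.

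\subsection{Asymptotic Form}
The exact solution $u=u^{\mathrm{app}}+v$ has order $9/8$. Its jump is nonzero and its speed is close to $\lambda_0$, so \eqref{eq:RH} implies \eqref{eq:Hug}. Hence $\N(u)=0$.

Apply Lemma \ref{lem:step} to $(0,\varphi,\Theta)$ with the increment $(V,0,0)$. By Lemmas \ref{lem:init} and \ref{lem:model}, if this increment has order $q$, then it has order $\min(q+1/16,11/8)$. So it has order $11/8$, that is, $L_\perp^\circ V=O_1(t^{3/2})$. The last sentence of Lemma \ref{lem:step} now shows that $L_0^\circ V$ solves the model equation with a source $O_*(t^{3/2})$. Therefore
\begin{equation}\label{eq:32}
V=O_1(t^{3/2}).
\end{equation}
Since $m\ge t^{1/2}$, the spacetime gradient of $V$ is bounded.

On $\K$ the two roots are $\mp t^{1/2}+O(t)$. Together with \eqref{eq:R} this gives the jump $[U]$ and the characteristic speeds on both sides. The entropy jump follows from \eqref{eq:ds}, in which $\kappa=-2\kappa_0t^{1/2}+O(t)$ and $\kappa_0\pi'''(0)=2\gamma+O(t^{1/2})$. We have obtained the following result.

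\begin{theorem}[Existence]\label{thm:ex}
Consider the relativistic or the Newtonian Euler equations in $d\ge1$ space dimensions, with any equation of state as in Section 2. Let a nondegenerate prior solution be given near $o\in\dB$. Then, for small $T$, the shock development problem has an admissible solution $(\varphi,U)$. In normalized coordinates it has the following properties.
\begin{enumerate}
\item $U$ solves \eqref{eq:cons} in $\mathcal D_T$, agrees with the prior solution on $\Cb$, and satisfies all the jump conditions \eqref{eq:RH} on $\K$. Together with the prior solution it is a weak solution in a neighborhood of $o$.
\item $\varphi$ is smooth for $t>0$, and $\varphi=O_*(t^2)$. In particular $\K$ lies in the past of $\mathcal B$.
\item $U-\Ub=O(t^{3/2})$ and $\p(U-\Ub)=O(1)$.
\item On $\K$,
\[
[U]=-2t^{1/2}R+O(t),\qquad(\lambda_0)_\pm-\p_t\varphi=\pm t^{1/2}+O(t),\qquad[s]=\frac{4\gamma\kappa_0^2}{3|p_s|}\,t^{3/2}+O(t^2).
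\]
In particular the determinism condition holds, and the entropy increases across $\K$.
\end{enumerate}
\end{theorem}

\section{Uniqueness}

Because Proposition \ref{prop:energy} holds down to $N=1/2$, a competing solution need not be known in advance to agree with ours to high order.

\begin{theorem}[Uniqueness]\label{thm:un}
Every admissible solution coincides, for small $T$, with the solution of Theorem \ref{thm:ex}.
\end{theorem}

\begin{proof}
Let $(\varphi^\sharp,U^\sharp)$ be admissible. Put
\[
\phi=\varphi^\sharp-\varphi,\qquad V^\sharp=(U^\sharp-\Ub)(t,\Psi+\chi_0\phi,y),\qquad Y=V^\sharp-V,\qquad\delta=|Y|+|\phi|/t.
\]
Integrating \eqref{eq:adm} from $t=0$ and from $\Cb$, we see that $V^\sharp$, $\delta$ and $D\phi$ are $o(t^{1/2})$. Hence $\mathcal E(Y,\phi)$ is finite for $N=1/2$. Let $H$ and $\dot g$ be the values of the left hand sides of \eqref{eq:lin1} and \eqref{eq:lin2} at $(Y,\phi)$, the coefficients being those of the solution $u$.

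The function $V^\sharp$ satisfies \eqref{eq:V} with its own coefficients and without the term $\chi_1n$. Replacing these coefficients by ours produces the error $o(t^{-1/2})(\delta+|D\phi|)$. By \eqref{eq:w} we have $\p_V^2\Gamma=O(1/t)$ and $\p_x\Gamma(z,V^\sharp)=o(t^{1/2})\varpi^{-5}$. With \eqref{eq:ksize} we find
\[
|H|\le o(t^{-1/2})\big(\delta+|D\phi|\big)+o(t^{1/2})\,\varpi^{-5}|\phi|.
\]
The wedge has width $O(t)$, and $\int\varpi^{-10}dx=O(t^{-7/2})$. Therefore $\|t^{1/2}H\|^2=o(1)\,\mathcal E(Y,\phi)$.

On $\K$, regard the left hand side of \eqref{eq:RH} as a function of $V$, $\varphi/t$ and $D\varphi$. It vanishes for both solutions, and it is affine in $D\varphi$. On the segment between the two solutions its second derivatives are bounded. This needs comment only for the terms containing the second $x$-derivatives of the two branches. These derivatives are $O(t^{-5/2})R+O(t^{-2})$, and they are multiplied by $\F^x-\varphi_a\F^a$, which is $O(t^{1/2})$ on $R$. So they contribute $O(t^{-2})$ to the second derivative in $\varphi$, as required.

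The linearization of \eqref{eq:RH} differs from the left hand side of \eqref{eq:lin2} only by $\F^t\M P\phi=O(|\phi|)$. Hence
\[
|\dot g|\le C\delta\big(\delta+|D\phi|\big)+C|\phi|=o(t^{1/2})\,\delta,
\]
and $|t^{-1/4}\dot g|_\K^2=o(1)\,\mathcal E(Y,\phi)$. Now \eqref{eq:energy} gives $\mathcal E\le o(1)\,\mathcal E$. Thus $Y=0$ and $\phi=0$ for small $T$.
\end{proof}

\begin{remark}
Admissibility does not depend on the coordinates. If the prior solution is nondegenerate at every point of a surface $\dB$, the local solutions therefore fit together to a solution in a neighborhood of all of $\dB$, whatever its topology. For the same reason the solution inherits every symmetry of the data. For spherically symmetric barotropic data we obtain a spherically symmetric solution of the problem treated in \cite{CL}.
\end{remark}

\section{Higher Regularity}

For $j=1,2$ let $x_j(t,y)=\Psi(t,j,y)$. The graph of $x_2$ is $\Cb$. The graph $\mathcal F$ of $x_1$ is smooth for $t>0$. Since $m_1=0$ on it, it is ruled by the flow lines issuing from $\dB$. It separates the fluid which has passed through the shock from the fluid which has not.

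\begin{theorem}[Regularity]\label{thm:reg}
The solution $U$ is $C^\infty$ in $\mathcal D_T\setminus(\Cb\cup\mathcal F)$, up to and including $\K$. For $t>0$ its first derivatives are continuous across $\mathcal F$ and across $\Cb$. For $j=1,2$ and $|r-j|\le1/8$,
\[
\big|\p_x(U-\Ub)(t,x,y)-\p_x(U-\Ub)(t,x_j,y)\big|\le C|x-x_j|^{1/2}.
\]
\end{theorem}

\begin{proof}
Let $\mathfrak A$ be the algebra of functions on $\{t>0,\ r\ne1,2\}$ all of whose tangential derivatives are locally Lipschitz. It contains $U$, $D\Psi$ and $\M^{-1}$. Suppose it contains all spacetime derivatives of $U$ of order at most $k$, and let $U'$ be one of order $k$. Differentiating \eqref{eq:ql} $k$ times shows that $U'_t+A^iU'_i+\M\p_xU'\in\mathfrak A$. Hence $\p_xU'\in\mathfrak A$, and then also $\p_aU'=U'_a-\Psi_a\p_xU'\in\mathfrak A$. By induction $U$ is smooth off $r=1,2$.

Now restrict to the strip $|r-j|\le1/8$, where $\varpi\simeq t^{1/3}$. For the exact solution $P=\p_xV$, and the $x$-derivative of the equation for $V$ is
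\[
\LL P+KP+\p_x\mathcal G=0.
\]
By \eqref{eq:32} and \eqref{eq:P}, we have $\xi:=L_jP=O_*(t^{1/2})$, while the other two blocks of $LP$ are $O_1(t^{1/2})$. We apply $L_j$ and replace every coefficient which is Lipschitz in $r$ by its value at $r=j$. The term containing $\p_rL_j$ carries the factor $m_j$. Using $\p_x\Ub=O_1(t^{-2/3})$ and $\p_x^2\Ub=O_1(t^{-5/3})$, we get
\[
\mathcal T_j\xi=a_0+a_1\xi+a_2(\xi,\xi)+O(t^{-1/6}|r-j|).
\]
Here $a_0=O_*(t^{-1/6})$, $a_1=O_*(t^{-2/3})$ and $a_2=O_*(1)$ are functions of $(t,y)$. They are integrable in $t$. So Picard iteration gives a solution $\xi^0(t,y)$ of the equation restricted to $r=j$, with $\xi^0$ and $\p_y\xi^0$ of size $O(t^{1/2})$. For $j=2$ we have $a_0=0$ and $\xi^0=0$. It follows that
\[
|\mathcal T_j(\xi-\xi^0)|\le Ct^{-2/3}|\xi-\xi^0|+Ct^{-7/6}|x-x_j|.
\]

We also have $\mathcal T_j(x-x_j)=O(t^{-2/3})|x-x_j|$. Hence $\ell=|x-x_j|$ changes only by a bounded factor along an integral curve. Followed backwards from a point with $\ell>0$, the curve leaves the strip at a time $t_0\simeq\ell$. There $|\xi-\xi^0|\le Ct_0^{1/2}$. Gronwall's inequality gives
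\[
|\xi-\xi^0|\le C\big(t_0^{1/2}+\ell\,t_0^{-1/6}\big)\le C\ell^{1/2}.
\]
The other blocks of $LP$ differ from their values at $r=j$ by $O(t^{1/2}|r-j|)=O(\ell^{1/2})$, and $L$ is Lipschitz in $r$. This proves the estimate and the continuity of $P$, which vanishes on $\Cb$. The remaining derivatives $\p_aV=V_a-\Psi_aP$ are then continuous too, and they also vanish on $\Cb$.
\end{proof}

\end{document}
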